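\documentclass[12pt,a4paper,leqno]{article}

\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}

\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\D}{\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\One}{\mathbf 1}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
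\newcommand{\Om}{\Omega}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Brownian loop soups as random dense sets:\\ loss of the intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The union of all loops of a Brownian loop soup is a random dense
$\si$-compact set. In $\R^3$ there is a critical intensity, positive and
finite, below which this set determines the intensity, and above which all
these sets are identically distributed: they can be coupled so as to be equal.
Their common distribution is that of the range of one Ornstein--Uhlenbeck
process. In the whole plane, every intensity gives the range of one Brownian
motion.
\end{abstract}

\section*{Introduction}

Tsirelson \cite{T1,T2} calls two random dense countable sets identically
distributed if they can be realized on one probability space so as to
coincide. He proves that independence and stationarity leave room for a single
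distribution, that of an unordered infinite sample. Such a set has no
intensity: the union of two independent copies is distributed like one copy.

The definition applies equally to uncountable sets. A basic example is the
\emph{trace} $X_\theta$ of the Brownian loop soup of intensity $\theta$
\cite{LW}, the union of the ranges of all its loops. The soup is quite unlike
an infinite sample. A bounded region contains only finitely many loops larger
than a given size, and $\theta$ is recovered by counting small loops. But the
trace does not say which of its arcs belong to the same loop. Does it still
determine $\theta$?

\begin{thm}
For the loop soup in $\R^3$ there exists $\theta_*\in(0,\infty)$ such that,
whenever $0<\theta<\theta'$,

(a) if $\theta>\theta_*$ then $X_\theta=X_{\theta'}$ a.s.\ under some coupling;

(b) if $\theta<\theta_*$ then $X_\theta\ne X_{\theta'}$ a.s.\ under every
coupling.

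\noindent
In case (a) the trace is distributed like the range of a single
Ornstein--Uhlenbeck process. In $\R^2$ the trace is distributed like the range
of a single Brownian motion, for every $\theta>0$. In dimension $4$ and higher
the trace always determines $\theta$.
\end{thm}

(See Theorems \ref{main} and \ref{range}.) The equality in (a) is exact, with
no exceptional points. For large $\theta$ it is achieved by cutting and
pasting: every loop of one soup is cut into finitely many arcs, and the arcs,
left where they are, are reassembled into two independent soups of the same
intensity (Remark \ref{paste}). Above $\theta_*$ the trace determines no
nonconstant random variable at all (Corollary \ref{nothing}).

Earlier results on the trace concern mainly its clusters. In a bounded simply
connected planar domain, for $\theta\le\frac12$, their outer boundaries form a
conformal loop ensemble whose parameter determines $\theta$ (Sheffield and
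Werner \cite{SW}). In $\R^3$, Jego and Lupu \cite{JL} prove that there is a
percolation transition, and that for large $\theta$ all loops belong to one
cluster. Lehmkuehler, Qian and Werner \cite{LQW} show that the occupation field
of the critical planar soup does not determine the trace. Qian and Werner
\cite{QW} show that the law of a point process of Brownian excursions in a
domain is determined by the law of its trace; by (a), the analogue for loop
soups fails.

The proof of (a) compares both traces with the union of an infinite sample of
loops, by means of Tsirelson's main lemma. This requires infinitely many
independent large loops, which must be manufactured from small ones.
Percolation is not enough, since the paths needed are exactly Brownian at all
scales. The central step, Theorem \ref{inside}, runs a three-dimensional
Brownian motion along the small loops of the soup, changing loops only finitely
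often in finite time. (Compare \cite{SS}, where the Brownian range in $\R^3$ is
the union of an independent simple path and the loops that meet it.) Drawing a
Markov chain out of a Poisson process is an idea of \cite{T2} and \cite{PT}.
Here the size of the next loop adapts to the local supply, and transience
prevents the sizes from collapsing. Reconnecting loops at their intersections
is known as rewiring \cite{W}; we need only that it preserves absolute
continuity.

Two questions are left open. We do not know whether $\theta_*$ is one of the
percolation thresholds of \cite{JL}, nor which alternative holds at $\theta_*$.
Also, the planar result uses arbitrarily large loops, and says nothing about a
bounded planar domain with $\theta>\frac12$.

\section[]{\raggedright Definitions and claims}
\label{sect1}

Probability spaces are assumed to be standard. A \emph{random $\si$-compact
set} is a union $X=K_1\cup K_2\cup\dots$ of random compact subsets of $\R^d$. A
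\emph{joining} of two probability spaces is a measure on their product with the
given marginals.

\begin{definition}
Random $\si$-compact sets $X,Y$ are \emph{identically distributed}, in symbols
$X\sim Y$, if $X=Y$ a.s.\ under some joining.
\end{definition}

The event $\{X=Y\}$ is coanalytic, hence measurable for every joining. Gluing
joinings shows that $\sim$ is transitive and is unaffected by extensions of the
probability spaces. If $X\sim Y$ then $X\cup Z\sim Y\cup Z$ for an independent
set $Z$.

A \emph{path} is a continuous map $\ga:[0,T]\to\R^d$; here $T=T(\ga)$ is its
duration, and $\ga[s,t]$ is its piece between times $s$ and $t$. Let
$p_t(x,y)=(2\pi t)^{-d/2}e^{-|x-y|^2/2t}$. Denote by $W^t_{xy}$ the law of the
Brownian bridge from $x$ to $y$ of duration $t$, multiplied by $p_t(x,y)$, and
put $W_{xy}=\int_0^\infty W^t_{xy}\,\D t$. A path is \emph{closed} if
$\ga(0)=\ga(T)$; this point is its \emph{root}. A \emph{loop} is a closed path
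considered up to cyclic shifts of time. Loops form a Polish space $\La$. The
\emph{loop measure} $\mu$ is the image on $\La$ of
\begin{equation}\label{mu}
\int_{\R^d}\D x\int_0^\infty\frac{\D t}t\,W^t_{xx}\,.
\end{equation}
It is $\si$-finite and invariant under isometries and Brownian scaling. The
\emph{soup} of intensity $\theta$ is the Poisson process on $\La$ with
intensity measure $\theta\mu$. The \emph{trace} of a family of loops is the
union of their ranges, and $X_\theta$ is the trace of the soup.

\begin{definition}
We denote by $S$ the trace of an infinite sequence of independent loops whose
common distribution is equivalent to $\mu$.
\end{definition}

Up to $\sim$, the choice of that distribution does not matter
(Prop.~\ref{crit}). Clearly, the union of two independent copies of $S$ is
distributed like $S$.

\begin{theorem}\label{main}
For each $d\ge2$ there exists $\theta_*\in[0,\infty]$ such that

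(a) $X_\theta\sim S$ for all $\theta>\theta_*$;

(b) if $0<\theta<\theta_*$ and $\theta'>\theta$, then
$X_\theta\ne X_{\theta'}$ a.s.\ under every joining.

\noindent
Moreover, $\theta_*=0$ for $d=2$; $0<\theta_*<\infty$ for $d=3$; and
$\theta_*=\infty$ for $d\ge4$.
\end{theorem}

In three dimensions the effect is produced by the small loops alone.

\begin{theorem}\label{small}
Let $d=3$. There exists $\theta_0<\infty$ with the following property. If
$\eps>0$ and a measurable $f:\La\to[0,\infty)$ satisfies $f\ge\theta_0$ on all
loops of diameter less than $\eps$, then the trace of the Poisson process with
intensity measure $f\mu$ is distributed like $S$.
\end{theorem}

Theorems \ref{main} and \ref{small} are proved in Sect.~\ref{sect5}. They rest
on a construction, carried out in Sect.~\ref{sect4}, that also gives the next
result.

\begin{theorem}\label{inside}
Let $d=3$, $\theta\ge\theta_0$ and $\eps>0$. The soup can be joined with a
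Brownian motion $\ga$, started uniformly in the unit cube, so that a.s.\ every
$\ga[0,t]$ is a concatenation of finitely many arcs of loops of the soup, all
these loops having diameter less than $\eps$.
\end{theorem}

The set $S$ is also the range of a single process.

\begin{theorem}\label{range}
Let $Z$ be the Brownian motion in $\R^2$, or the Ornstein--Uhlenbeck process
$\D Z_t=\D B_t-Z_t\,\D t$ in $\R^2$ or $\R^3$, with any starting point. Then
$\{Z_t:0<t<\infty\}\sim S$.
\end{theorem}

For the proof see Sect.~\ref{sect3}. In particular, the ranges of two
independent planar Brownian motions (starting points excluded) together make up
the range of a third one.

\begin{corollary}\label{nothing}
Let $Y\sim S$, and let $F$ be a real random variable on the probability space
of $Y$. Assume that $Y(\om)=Y(\om')$ implies $F(\om)=F(\om')$ for all
$\om,\om'$ in a set of full measure. Then $F$ is a.s.\ constant.
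\end{corollary}

\begin{proof}
Join $\om$ with a sample $\la=(\la_n)_n$ of trace $Y(\om)$, and let
$k(\la,\cdot)$ be the conditional distribution of $\om$. Given a finite
permutation $\pi$, draw $\om$ from $k(\la,\cdot)$ and, independently, $\om'$
from $k(\pi\la,\cdot)$. Then $F(\om)=F(\om')$ a.s. Thus $F$ is a.s.\ a function
of $\la$, invariant under finite permutations, and the Hewitt--Savage law
applies.
\end{proof}

\section[]{\raggedright Rewiring and absolute continuity}
\label{sect2}

In this section and the next, $d\in\{2,3\}$.

A \emph{diagram} $\Gamma$ is a finite directed graph (multiple edges and edges
from a vertex to itself are allowed) together with finitely many
\emph{circles}, which carry no vertices. A \emph{configuration} on $\Gamma$
assigns a point $x_v\in\R^d$ to each vertex $v$, a path from $x_u$ to $x_v$ to
each edge $u\to v$, and a loop to each circle. Configurations carry the
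$\si$-finite measure
\[
M_\Gamma=\prod_v\D x_v\prod_{u\to v}W_{x_ux_v}\prod_{\text{circles}}\mu\,.
\]
For a single edge with distinct ends this is $M=\iint W_{xy}\,\D x\,\D y$.

\begin{definition}
A random configuration on a random diagram is \emph{regular} if, for each
$\Gamma$, its distribution restricted to the event that the diagram is $\Gamma$
is absolutely continuous w.r.t.\ $M_\Gamma$.
\end{definition}

We allow the configuration to be defined only on a part of the probability
space. A finite list of loops is a configuration on a diagram made of circles.
Note that a configuration selected, by whatever measurable rule, from countably
many regular ones is regular.

By the Markov property, concatenation gives a correspondence
\begin{equation}\label{markov}
\int W_{xz}\otimes W_{zy}\,\D z\quad\longleftrightarrow\quad
W_{xy}(\D\ga)\,\One_{(0,T(\ga))}(t)\,\D t\,,
\end{equation}
where $t$ is the duration of the first piece. Similarly, invariance of
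$\int W^t_{xx}\,\D x$ under cyclic shifts shows that for $f\ge0$,
\begin{equation}\label{root}
\text{the image of }\int f(x)\,W_{xx}\,\D x\text{ on $\La$ is }
\Big(\int_0^{T(\la)}f(\la(u))\,\D u\Big)\mu(\D\la)\,.
\end{equation}
Hence two operations preserve regularity. One is \emph{subdividing} an edge at
a time whose conditional distribution, given the configuration, is absolutely
continuous. The other is \emph{erasing} a vertex with one incoming and one
outgoing edge, by concatenating their paths (if they are the same edge, a
circle results).

The next lemma is a form of the existence of the intersection local time (see
\cite{GHR}).

\begin{lemma}\label{cross}
For all $x,y,x',y'$, the image of
$\int W_{xz}\otimes W_{zy}\otimes W_{x'z}\otimes W_{zy'}\,\D z$ under
concatenation of the first two and of the last two paths is absolutely
continuous w.r.t.\ $W_{xy}\otimes W_{x'y'}$.
\end{lemma}

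\begin{proof}
Fix the total durations $T,T'$. Let $b,b'$ be the corresponding independent
bridges, and $q_{s,s'}$ the density of $b_s-b'_{s'}$. It suffices to show, for
compact intervals $I\subset(0,T)$ and $I'\subset(0,T')$, that the measure
\[
\rho(F)=\int_{I\times I'}q_{s,s'}(0)\,
\Ex\big(F(b,b')\,\big|\,b_s-b'_{s'}=0\big)\,\D s\,\D s'
\]
is absolutely continuous w.r.t.\ the law of $(b,b')$. For bounded continuous
$F$ we have $\rho(F)=\lim_{\eta\to0}\Ex\,F(b,b')Z_\eta$, where
$Z_\eta=\int_{I\times I'}p_\eta(b_s,b'_{s'})\,\D s\,\D s'$.

In each coordinate the covariance matrix of $(b_s,b_u)$ has determinant at
least $c|s-u|$ for $s,u\in I$, and likewise for $b'$. The determinant is
superadditive on positive semidefinite matrices. So the joint density of
$b_s-b'_{s'}$ and $b_u-b'_{u'}$ is at most $c'(|s-u|+|s'-u'|)^{-d/2}$. This
bound is integrable over $(I\times I')^2$, since $d\le3$. Therefore
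$\sup_\eta\Ex Z_\eta^2<\infty$ and
$|\rho(F)|\le\mathrm{const}\cdot\|F(b,b')\|_2$, which gives $\rho$ a square
integrable density.
\end{proof}

A vertex with two incoming and two outgoing edges can be erased in two ways,
according to which outgoing edge continues which incoming one.

\begin{lemma}\label{erase}
Either way of erasing such a vertex preserves regularity.
\end{lemma}

\begin{proof}
Subdivide the edges from this vertex to itself, if any. Now four distinct edges
meet there. Apply Lemma \ref{cross} for each position of the other vertices,
and then erase the auxiliary vertices.
\end{proof}

We need the inverse operations, too. To \emph{pinch} a path $\al$ is to choose
times $0<s<t<T(\al)$ with $\al(s)=\al(t)$ and create a vertex there. The edge
becomes three edges, and $\al[s,t]$ is the \emph{pinched loop}. To \emph{tie}
two paths $\al,\al'$ is to choose interior times with $\al(s)=\al'(s')$ and
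create a vertex there. The two edges become four.

\begin{lemma}\label{pinch}
(a) There are a measurable set $C$ of paths and a Markov kernel that pinches
each $\al\in C$, with two properties. First, applied to an edge with distinct
ends, on the event that its path lies in $C$, the kernel preserves regularity.
Second, let $\al$ be governed by a finite measure equivalent to the restriction
of $M$ to $\{\al(0)\in E\}$, where $E$ has positive Lebesgue measure. Then the
resulting measure of the pinched loop, on $\{\al\in C\}$, is equivalent to
$\mu$.

(b) There are a measurable set $C'$ of pairs of paths and a Markov kernel that
ties each pair of $C'$ and preserves regularity when applied to two edges with
four distinct ends. For $M$-almost all $\al$ we have
$M\{\al':(\al,\al')\in C'\}>0$.
\end{lemma}

\begin{proof}
(a) Let $\Gamma$ be the diagram with edges $u\to v$, $v\to v$, $v\to w$, and
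$\rho$ a probability measure equivalent to $M_\Gamma$. By Lemma \ref{erase},
the concatenation of the three paths has under $\rho$ a distribution $hM$. Put
$C=\{h>0\}$, and take for the kernel the conditional distribution of the two
junction times. Then $M|_C$ followed by the kernel is equivalent to $M_\Gamma$.

The measure of any diagram containing the given edge is $M$ times a kernel that
depends only on the two endpoints of the path. The measure of the pinched
diagram is $M_\Gamma$ times the same kernel. This proves the first property.
The second holds because the marginal of $M_\Gamma|_{\{x_u\in E\}}$ on the edge
$v\to v$ has the same null sets as $\int W_{xx}\,\D x$.

(b) Argue in the same way with the star of two incoming and two outgoing edges,
getting a distribution $h\cdot(M\otimes M)$ and $C'=\{h>0\}$. By
\eqref{markov} its first marginal is equivalent to $M$, which is the last
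claim.
\end{proof}

After a pinch, erasing the new vertex in the other way detaches the pinched
loop. We call the combined operation \emph{cutting off} a loop.

\section[]{\raggedright Samples and recurrence}
\label{sect3}

\begin{lemma}[Tsirelson {\cite[Lemma 1.2]{T2}}]\label{ts}
Consider two sequences of random variables with values in $(0,1)$. Assume, for
each sequence, that every finite initial segment has a density, and that the
conditional densities of the $n$-th term given the preceding terms have, a.s.,
an infinite sum over $n$ at almost every point. Then under some joining the two
sequences a.s.\ have the same set of terms.
\end{lemma}

The lemma holds also for loops, with densities taken w.r.t.\ $\mu$. Indeed,
$\La$ with a probability measure equivalent to $\mu$ is isomorphic (mod~$0$) to
$(0,1)$.

\begin{proposition}\label{crit}
Let $G_1,G_2,\dots$ be random finite lists of loops, possibly empty, such that
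the concatenated list $G_1\dots G_k$ is regular for each $k$. Assume that
\[
\Pb\big(\,G_k\text{ is nonempty and its first loop lies in }A\,\big|\,
G_1,\dots,G_{k-1}\big)\ge\int_Ag_k\,\D\mu
\]
for all measurable $A\subset\La$, where $g_k\ge0$ are nonrandom and
$\sum_kg_k=\infty$ almost everywhere. Then, under some joining, the set of all
these loops is the set of terms of the sample defining $S$. In particular their
trace is distributed like $S$.
\end{proposition}

\begin{proof}
By the conditional Borel--Cantelli lemma, infinitely many lists are nonempty.
Concatenate them into a sequence $\la_1,\la_2,\dots$; its initial segments are
regular. Let $f_n$ be the conditional density of $\la_n$ given
$\la_1,\dots,\la_{n-1}$.

Let $E_{k,n}$ be the event that $G_1,\dots,G_{k-1}$ have $n-1$ members in all,
and put $y_n=\sum_k\One_{E_{k,n}}g_k$. For fixed $n$ the events
$E_{k,n}\cap\{G_k\ne\emptyset\}$ are disjoint, and on the $k$-th of them
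$\la_n$ is the first loop of $G_k$. Hence
$f_n(\la)\ge\Ex(y_n(\la)\mid\la_1,\dots,\la_{n-1})$ a.s., for almost all $\la$.
For such $\la$ and every $K$,
\[
\Ex\sum_ny_n(\la)\One_{\{f_1(\la)+\dots+f_n(\la)\le K\}}\le
\Ex\sum_nf_n(\la)\One_{\{f_1(\la)+\dots+f_n(\la)\le K\}}\le K\,.
\]
Since $\sum_ny_n=\sum_kg_k=\infty$, we get $\sum_nf_n(\la)=\infty$ a.s. Lemma
\ref{ts} applies.
\end{proof}

A Poisson process with intensity measure $f\mu$, $f<\infty$, splits into
countably many independent finite Poisson processes. We call them its
\emph{finite parts}. Each of them, taken in random order, is a regular list.

\begin{corollary}\label{absorb}
If $X_\theta$ is independent of $S$ then $S\cup X_\theta\sim S$.
\end{corollary}

\begin{proof}
Let $G_k$ be the $k$-th loop of the sample followed by the $k$-th finite part
of the soup.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{range}}]
Independently of $Z$ choose times $\tau_n$, $n\in\Z$, as follows: $\tau_0$ and
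$\tau_{n+1}-\tau_n$ for $n\ge0$ are independent standard exponential variables,
and $\tau_{n-1}$ is uniform on $(0,\tau_n)$ for $n\le0$. Put
$\al_n=Z[\tau_n,\tau_{n+1}]$. On bounded time intervals the law of $Z$ is
equivalent to the Wiener measure. So every finite string
$\al_a,\al_{a+1},\dots,\al_b$ is a regular configuration on a chain of edges.

The Markov chain $(Z(\tau_n))_{n\ge0}$ visits the unit ball infinitely often.
Let $q_t$ be the transition density of $Z$, and
$h(y)=\inf_{|x|\le1}\int_1^2e^{-t}q_t(x,y)\,\D t>0$. On the event
$|Z(\tau_{n-1})|\le1$, $n\ge1$, the conditional distribution of $\al_n$ given
the history up to $\tau_{n-1}$ dominates a fixed finite measure $M_0$, that of
$Z$ run for an exponential time from the initial measure $h(y)\,\D y$. The
measure $M_0$ is equivalent to $M$.

Put $n_0=0$ and define $m_k,n_k$ for $k\ge1$ recursively. Let $m_k$ be the
first $m\ge n_{k-1}+2$ such that $|Z(\tau_{m-1})|\le1$ and $\al_m\in C$. Cut
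off a loop $\xi_k$ from $\al_{m_k}$. Let $n_k$ be the first $n\ge m_k+2$ such
that $(\al_{-k},\al_n)\in C'$. Tie these two paths, which gives times
$u_k\in(\tau_{-k},\tau_{-k+1})$ and $v_k\in(\tau_{n_k},\tau_{n_k+1})$ with
$Z(u_k)=Z(v_k)$. The bound by $M_0$ and Lemma \ref{pinch} show that $m_k,n_k$
are a.s.\ finite.

Let $\eta_1$ be the loop $Z[u_1,v_1]$ with $\xi_1$ removed. For $k\ge2$ let
$\eta_k$ be the loop made of $Z[u_k,u_{k-1}]$ and $Z[v_{k-1},v_k]$, with
$\xi_k$ removed. Put $G_k=(\xi_k,\eta_k)$. Since $u_k\to0$ and $v_k\to\infty$,
the trace of all these loops is $\{Z_t:t>0\}$.

The list $G_1\dots G_k$ consists of the circles obtained from the string
$\al_{-k},\dots,\al_{n_k}$ by pinching, tying, and erasing all vertices except
the two ends. It is regular by Lemmas \ref{erase} and \ref{pinch}. Finally,
keep only the contribution of the first $m\ge n_{k-1}+2$ with
$|Z(\tau_{m-1})|\le1$. By \ref{pinch}(a), the conditional distribution of
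$\xi_k$ given $G_1,\dots,G_{k-1}$ dominates $g\mu$, where $g>0$ almost
everywhere and does not depend on $k$. Prop.~\ref{crit} applies.
\end{proof}

\begin{proposition}\label{plane}
If $d=2$ then $X_\theta\sim S$ for every $\theta>0$.
\end{proposition}

\begin{proof}
Realize the soup by closed paths, according to \eqref{mu}. Call a closed path
\emph{special} if its root $x$, its duration $t$ and its hitting time $H$ of
the closed unit disc satisfy
\[
|x|\ge2\,,\qquad 3|x|^2\le t\le4|x|^2\,,\qquad H\le|x|^2\,.
\]
For the Brownian motion $B$ started at $x$, the mean time spent in the disc
before time $|x|^2$ is bounded below, and conditionally on $H\le|x|^2$ it is
$O(\log|x|)$. Thus $\Pb_x(H\le|x|^2)\ge c/\log|x|$, and
\[
W^t_{xx}\big(H\le|x|^2\big)=\Ex_x\big(p_{t-H}(B_H,x);\,H\le|x|^2\big)
\ge\frac{c'}{|x|^2\log|x|}\,.
\]
So the special paths have infinite total intensity, which is finite for bounded
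$x$. Choose $2=\rho_1<\rho_2<\dots\to\infty$ such that those with
$\rho_k\le|x|<\rho_{k+1}$ have intensity $1$.

If this $k$-th group is nonempty, pick one of its paths at random. Draw $U$
uniform on $(1,2)$ and $V$ standard exponential. If $V\le\rho_k^2-2$, subdivide
the path at $H+U$ and $H+U+V$, and let $\al$ be the piece in between. Given
$x,t,U,V$ and the path up to time $H$, its continuation for the time
$u=U+V\le|x|^2$ has density $p_{t-H-u}(y,x)/p_{t-H}(z,x)$ w.r.t.\ the Brownian
motion, where $z$ and $y$ are its two ends. This density is at least $e^{-2}$
if $|y|\le\rho_k$. Hence the distribution of $\al$ dominates the restriction of
\[
(1-e^{-1})\,e^{-2}\,h(\al(0))\,e^{-T(\al)}\,M(\D\al)\,,\qquad
h(y)=\min_{|z|\le1,\;1\le u\le2}p_u(z,y)\,,
\]
to the set $\{T(\al)\le\rho_k^2-2,\ |\al(T)|\le\rho_k\}$. These sets increase
to the whole space.

If $\al\in C$, cut off a loop from it; the chosen path splits into two loops.
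Let $G_k$ consist of the pinched loop (if any), the rest of the chosen path,
the other paths of the group, and the $k$-th finite part of the non-special
paths, all roots being forgotten. The lists $G_k$ are independent and regular.
By \ref{pinch}(a) they satisfy the condition of Prop.~\ref{crit} with
$g_k\uparrow g>0$.
\end{proof}

\section[]{\raggedright Existence of Brownian paths in the soup}
\label{sect4}

From now on $d=3$, unless stated otherwise. A bounded set is now met by only
finitely many large loops, and the argument of Prop.~\ref{plane} is not
available. We shall follow a small loop for a while, switch at a random time to
another loop through the current point, and so on. The next loop can be drawn
from a Poisson process if its distribution has a bounded density w.r.t.\ $\mu$.
We first arrange this without biasing the arc to be followed.

Put $r_j=2^{-j}$. A \emph{cube of level $j$} is a half-open dyadic cube of side
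$r_j$. For a measure $m$ on $\R^3$ let
\[
\|m\|=\sup_x\int|x-y|^{-3/2}\,m(\D y)\,.
\]
From any starting point, the total time spent by the Brownian motion $B$ in a
ball of radius $\rho$ has mean at most $\rho^2$, hence $k$-th moment at most
$k!\,\rho^{2k}$. Take $k=16$ and use the Borel--Cantelli lemma over dyadic
grids: a.s., $B[0,1]$ spends time $O(\rho^{7/4})$ in every ball of radius
$\rho$, uniformly. So its occupation measure has finite norm $\|\cdot\|$. We
fix $R$ so large that the uniform distribution on the unit cube has norm at
most $R$, and
\begin{equation}\label{R}
\Pb\Big(\max_{t\le1}|B_t-B_0|>R\ \text{ or }\
\Big\|\int_0^1\de_{B_t}\,\D t\Big\|>R\Big)\le0.02\,.
\end{equation}

\begin{definition}
A measure $m$ is \emph{good} for a cube $Q$ of level $j$ if its mass is at most
$1$, it is carried by the closed ball of radius $(R+1)r_j$ around the center of
$Q$, and $\|m\|\le Rr_j^{-3/2}$.
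\end{definition}

Until the end of Lemma \ref{density}, $Q$ has level $0$ and $m$ is good for
$Q$. Let $P_t$ be the heat semigroup, $m_n=P_{2^{-n}}m$, and for a path or loop
$\ga$,
\[
a_n(\ga)=\int_0^{T(\ga)}m_n(\ga(u))\,\D u\,,\qquad
A_m(\ga)=\sup_{n\ge0}a_n(\ga)\,.
\]
The functional $A_m$ is subadditive under (countable) concatenation and
invariant under time reversal.

\begin{lemma}\label{A}
There is $c_0$, depending only on $R$, such that

(a) $\Ex_x\,A_m(B[0,t])\le c_0t^{1/8}$ for all $x$ and all $t\le8$;

(b) $\Ex\,(A_m(\be)+\diam\be)\le c_0$ for every Brownian bridge $\be$ whose
duration is in $[1,8]$ and whose ends are at distance at most $4R$.

\noindent Moreover,

(c) on loops of duration in $(1,8)$, the image of $\int W_{xx}\,m(\D x)$ is at
most $A_m\,\mu$.
\end{lemma}

\begin{proof}
Below, $c$ denotes constants depending only on $R$.

(a) The bound $p_v(x,y)\le\mathrm{const}\cdot v^{-3/4}|x-y|^{-3/2}$ gives
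$\|P_vm\|_\infty\le cv^{-3/4}$. Let $f=m_n-m_{n+1}$ and $\eta=2^{-n}$. Then
$\|\int_0^tP_v|f|\,\D v\|_\infty\le ct^{1/4}$, and
\[
\Big|\int_0^sP_vf\,\D v\Big|=
\Big|\int_{s+\eta/2}^{s+\eta}P_vm\,\D v-\int_{\eta/2}^{\eta}P_vm\,\D v\Big|
\le c\eta^{1/4}\quad\text{for all }s\,.
\]
By the Markov property,
\[
\Ex_x\Big(\int_0^tf(B_u)\,\D u\Big)^2=
2\,\Ex_x\int_0^tf(B_u)\int_0^{t-u}P_vf(B_u)\,\D v\,\D u
\le c\,t^{1/4}2^{-n/4}\,.
\]
Sum the square roots over $n$, and note that $a_0(B[0,t])\le ct$.

(b) The first half of $\be$, and the reversed second half, have densities
bounded by $c$ w.r.t.\ the Brownian motion. Apply (a) and subadditivity.

(c) Let $O$ be the open set of loops with duration in $(1,8)$ that lie in a
given open ball. Let $F\ge0$ be bounded, continuous, and zero outside $O$. The
function $x\mapsto W_{xx}(F)$ is bounded and continuous, so by \eqref{root},
\[
\int W_{xx}(F)\,m(\D x)=\lim_n\int W_{xx}(F)\,m_n(x)\,\D x
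=\lim_n\int Fa_n\,\D\mu\le\int FA_m\,\D\mu\,.
\]
Both measures are finite on $O$, the second one by (b). The inequality
therefore extends to Borel subsets of $O$.
\end{proof}

We put $L=50c_0$ and $D=5R+L+1$.

\begin{definition}\label{carrier}
A \emph{$(Q,m)$-carrier} rooted at $x$ is the following random closed path. Run
a Brownian motion from $x$ through consecutive pieces called \emph{windows}, of
levels $i=-1,0,1,\dots$ The window $w$ of level $i$ ends at its own time
$r_i^2$, or earlier, at the infimum of the times $t$ that violate one of
\begin{equation}\label{stop}
\begin{gathered}
|w(t)-w(0)|\le Rr_i\,,\qquad
\Big\|r_i^{-2}\int_0^t\de_{w(u)}\,\D u\Big\|\le Rr_i^{-3/2}\,,\\
A_m(w[0,t])\le L\,2^{-i/4}\,.
\end{gathered}
\end{equation}
After all the windows, return to $x$ by a Brownian bridge $\be$ of duration
uniform on $(1,2)$, conditioned on $A_m(\be)+\diam\be\le L$.
\end{definition}

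The left-hand sides in \eqref{stop} are left continuous in $t$; for the last
two, this is because they are suprema of increasing left continuous functions.
So \eqref{stop} still holds at the end of the window. Call a window \emph{full}
if its duration is $r_i^2$. By \eqref{R}, Lemma \ref{A}(a) and the strong
Markov property,
\begin{equation}\label{full}
\text{given the preceding windows, a window is full with probability }\ge0.96\,.
\end{equation}

For a cube $Q$ of level $j$, let $\La_Q$ be the set of loops of duration in
$(r_j^2,8r_j^2)$ lying within distance $Dr_j$ of the center of $Q$. It has
finite measure $\mu$.

\begin{lemma}\label{density}
The distribution of the carrier rooted at $x$ is absolutely continuous w.r.t.\
$W_{xx}$. Let $\kappa_{Q,m}$ be the image on $\La$ of this distribution
integrated against $m(\D x)$. Then $\kappa_{Q,m}\le c_1\,\mu|_{\La_Q}$, where
$c_1$ depends only on $R$.
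\end{lemma}

\begin{proof}
Together the windows form $B[0,\tau]$ for a stopping time $\tau$ of the right
continuous Brownian filtration. Summation over $i\ge-1$ gives
\[
\tau\le\tfrac{16}3\,,\qquad\max_{t\le\tau}|B_t-x|\le4R\,,\qquad
A_m(B[0,\tau])\le8L\,.
\]
Let $y=B_\tau$. By Lemma \ref{A}(b), the condition imposed on $\be$ has
probability at least $0.98$. Also $p_t(y,x)$ is bounded below for $t\in(1,2)$.
So the conditional distribution of $\be$ is at most $cW_{yx}$. By the strong
Markov property, $B[0,\tau]$ followed by a path governed by $W_{yx}$ is
governed by the restriction of $W_{xx}$ to $\{\tau<T\}$. Thus the distribution
of the carrier is at most $cW_{xx}$. As a loop, the carrier lies in
$\La_Q\cap\{A_m\le9L\}$. Lemma \ref{A}(c) gives the claim with $c_1=9Lc$.
\end{proof}

Carriers for cubes of other levels are defined by Brownian scaling. For a cube
of level $j$ the windows have levels $j-1,j,j+1,\dots$ Both \eqref{full} and
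Lemma \ref{density} persist, with the same constants.

Fix an integer $N\ge40(R+1)^2+1$. To every cube $Q$ of level $\ge0$ we attach
$N$ \emph{packets}. These are Poisson processes with intensity measure
$3c_1\mu|_{\La_Q}$, all packets being independent. A loop belongs to a bounded
number of the sets $\La_Q$. Hence there is $\theta_0<\infty$ such that
\begin{equation}\label{theta0}
\text{the total intensity measure of all packets is at most }\theta_0\mu\,.
\end{equation}
This is the constant of Theorems \ref{small} and \ref{inside}. The packets will
be generated (`opened') only when needed, which is legitimate by the following
remark.

\begin{lemma}\label{defer}
Suppose that distinct packets are opened one after another. Suppose that the
choice of the next one is determined by the past (auxiliary randomness
included), and that, given this past, its content has the prescribed Poisson
distribution. Generate the packets never opened independently, at the end. Then
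all packets are independent and have the prescribed distributions.
\end{lemma}

\begin{proof}
Take bounded functions of finitely many packets. Form their product, replacing
each function by its prescribed mean as long as its packet is not opened. This
is a bounded martingale.
\end{proof}

Let $w$ be a window of level $i$ and duration $\ell$, starting in a cube $Q$ of
level $i$. By \eqref{stop}, the measure
$m=r_i^{-2}\int_0^\ell\de_{w(u)}\,\D u$ is good for $Q$. We \emph{open a packet
of $Q$ along $w$} as follows. Draw a Poisson variable $\nu$ of mean $3$ and
independent times $\si_1,\si_2,\dots$ uniform on $(0,r_i^2)$. For each
$k\le\nu$ with $\si_k<\ell$, draw independently a $(Q,m)$-carrier rooted at
$w(\si_k)$. As loops, these carriers form a Poisson process with intensity
measure $3\kappa_{Q,m}$. Add an independent Poisson process with intensity
measure $3c_1\mu|_{\La_Q}-3\kappa_{Q,m}$, which is nonnegative by Lemma
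\ref{density}. The result has the distribution of a packet, whatever $w$ is.
The opening \emph{succeeds} if $\nu\ge1$ and $\si_1<\ell$; the carrier rooted
at $w(\si_1)$ is then \emph{chosen}. All other loops of the packet are
\emph{spare}.

Now let $J_0\ge0$ be such that no packet of level $\ge J_0$ has been opened. We
define a \emph{walk}.

\emph{Start.} Put $J=J_0$ and pick at random a cube $Q\subset[0,1)^3$ of level
$J$. Open one of its packets as above, but with $m$ the uniform distribution on
$Q$ and $\nu$ roots drawn from $m$. If $\nu=0$, increase $J$ by one and start
afresh. Otherwise choose the first carrier, and make its first window, of level
$J-1$, current. The root of this carrier is uniform on $[0,1)^3$.

\emph{Step.} Let the current window $w$ have level $i$. If $i\ge J$ and the
cube of level $i$ containing $w(0)$ has an unopened packet, open it along $w$.
Otherwise the step is \emph{blocked}. If the opening succeeds, the walk follows
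$w$ up to time $\si_1$, and the first window of the chosen carrier becomes
current; its level is $i-1$. In all other cases the step \emph{fails}: the walk
follows $w$ to its end, and the next window of the same carrier becomes
current; its level is $i+1$.

Let $\la_1,\la_2,\dots$ be the chosen carriers, $t_n$ the time for which
$\la_n$ is followed, and $\ga$ the path traced by the walk.

\begin{proposition}\label{walk}
Almost surely, infinitely many carriers are chosen and $\sum_nt_n=\infty$. The
path $\ga$ is a Brownian motion.
\end{proposition}

\begin{proof}
Let $\G_n$ be generated by $J$, the root of $\la_1$, and, for each of the first
$n$ steps, the entire window and the variables $\nu,\si_1$. It contains neither
later windows nor return bridges. Given $\G_{n-1}$, the level and the starting
point of the $n$-th step are known, as is whether it is blocked. Its window is
a fresh Brownian motion stopped by the rule of Definition \ref{carrier}, and
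$\nu,\si_1$ are independent of it. So the piece followed in this step is a
Brownian motion run until a randomized stopping time. By the strong Markov
property and induction on $k$,
\begin{equation}\label{fresh}
\begin{gathered}
\text{given $\G_n$, the pieces of steps $n+1,\dots,n+k$, continued by}\\
\text{an independent Brownian motion, form a Brownian motion.}
\end{gathered}
\end{equation}

Consider a cube $Q$ of level $i$. A step of level $i$ that starts in $Q$ stays
in the ball of radius $(R+1)r_i$ around its center. By \eqref{full}, its
conditional mean duration is at least $r_i^2/4$. By \eqref{fresh}, the
conditional mean of the whole future time spent in this ball is at most
$(R+1)^2r_i^2$. Therefore,
\begin{equation}\label{returns}
\begin{gathered}
\text{given $\G_n$, the mean number of later steps of level $i$}\\
\text{starting in $Q$ is at most $4(R+1)^2$.}
\end{gathered}
\end{equation}

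We condition on $J$, fix integers $n,q$, and stop after the $n$-th step or
after the $q$-th step of level $J-1$, whichever comes first. Among the steps of
level $i$ made until then, let $u_i,s_i,f_i$ be the \emph{mean} numbers of
unblocked, successful and failed ones. (Blocked steps count as failed.) Then
$s_{J-1}=0$ and $f_{J-1}\le q$. For $i\ge J$ we have three inequalities.

First, an unblocked step succeeds with conditional probability at least
$0.96\,(1-e^{-3})>0.9$. So $s_i\ge0.9\,u_i$.

Second, a blocked step of level $i$ starts in a cube whose packets have all
been opened, at least $N-1$ of them by steps. The mean number of cubes of level
$i$ so exhausted is at most $u_i/(N-1)$. Apply \eqref{returns} at the moment
when a cube is exhausted: the mean number of blocked steps of level $i$ is at
most $4(R+1)^2u_i/(N-1)\le0.1\,u_i$. So $f_i\le u_i-s_i+0.1\,u_i\le0.2\,u_i$.

Third, the level starts at $J-1$ and moves by $\pm1$. Every move from $i$ to
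$i-1$ is preceded by its own move from $i-1$ to $i$. So $s_i\le f_{i-1}$.

Together these give
\[
f_i\le\tfrac29\,f_{i-1}\,,\qquad\sum_i(s_i+f_i)\le2\sum_if_i\le3q\,.
\]
The bound does not depend on $n$. Hence the $q$-th step of level $J-1$ occurs
a.s., for every $q$. Each return to this level requires a new carrier. Each
step of this level lasts for the time $r_{J-1}^2$ with conditional probability
at least $0.96$, so the total time is infinite. Now \eqref{fresh} with $n=0$
and $k\to\infty$ shows that $\ga$ is a Brownian motion.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{inside}}]
Take $J_0$ with $2Dr_{J_0}<\eps$ and run the walk. By Lemma \ref{defer} and
\eqref{theta0}, the packets together with an independent Poisson process form a
soup of intensity $\theta$.
\end{proof}

The root of $\la_{k+1}$ is $\la_k(t_k)$. Let $\om_n$ be the closed path that
follows $\ga$ for the time $t_1+\dots+t_{n-1}$, goes around $\la_n$, and
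returns along the unused parts of $\la_{n-1},\dots,\la_1$. It traverses each
arc of $\la_1,\dots,\la_n$ once.

\begin{lemma}\label{reg}
For each $n$, the closed path $\om_n$, together with the list of the spare
loops produced up to and including the opening that yields $\la_n$, is a
regular configuration.
\end{lemma}

\begin{proof}
The root of $\la_1$ has a density. Given everything drawn before it, and its
root $x$, the carrier $\la_k$ has a distribution absolutely continuous w.r.t.\
$W_{xx}$ (Lemma \ref{density}). Given, in addition, $\la_k$ and its windows,
the time $t_k$ has an absolutely continuous distribution. Indeed, it is one of
countably many variables, each being the starting time of a window plus a
uniform variable. By \eqref{markov}, $(\la_1,t_1,\dots,t_{n-1},\la_n)$ is thus
a regular configuration on the diagram with vertices $v_1,\dots,v_n$ and edges
$v_k\to v_{k+1}$, $v_{k+1}\to v_k$ for $k<n$, and $v_n\to v_n$. Erasing
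$v_n,\dots,v_2$ gives $\om_n$, which is regular by Lemma \ref{erase}.

The spare loops do not affect the walk. Condition on the cubes picked at the
start, the chosen carriers with their windows, and all the variables
$\nu,\si_1$. Then the spare loops of different packets are independent. Those
of one packet come from the independent trials $2,\dots,\nu$, each governed by
$\kappa_{Q,m}\ll\mu$, and from a Poisson process with absolutely continuous
intensity measure. So their list is conditionally regular.
\end{proof}

\section[]{\raggedright Proving the main results}
\label{sect5}

\begin{proof}[Proof of Theorem \textup{\ref{small}}]
Take $j_0\ge0$ with $2Dr_{j_0}<\eps$. By \eqref{theta0}, the given Poisson
process is the union of the packets of levels $\ge j_0$ and an independent
Poisson process $\Pi$. We enumerate these packets and open them in stages,
finitely many at each stage. Stage $k$ produces a list $G_k$.

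At stage $k$ choose $J_0\ge j_0$ exceeding the levels of all packets opened so
far, and draw a standard exponential variable $\zeta$. Run the walk until the
first carrier $\la_n$ with $t_1+\dots+t_{n-1}>\zeta$ is chosen. This takes
finitely many steps, by Prop.~\ref{walk}. Subdivide $\om_n$ at time $\zeta$.
Its first piece is $\al=\ga[0,\zeta]$, whose conditional distribution given the
earlier stages is
\[
\One_{[0,1)^3}(\al(0))\,e^{-T(\al)}\,M(\D\al)\,.
\]
This distribution does not depend on $k$, however small the available loops
have become. If $\al\in C$, cut off a loop from it. Erase the two remaining
vertices.

Let $G_k$ consist of the pinched loop (if any), the rest of $\om_n$, the spare
loops of the stage, the content of the $k$-th packet if it is still unopened
(we open it now), and the $k$-th finite part of $\Pi$.

Every packet is eventually opened. By Lemma \ref{defer}, the packets and $\Pi$
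form a Poisson process with intensity measure $f\mu$. Its trace is the trace of
$G_1,G_2,\dots$ By Lemmas \ref{reg}, \ref{pinch} and \ref{erase}, each $G_k$ is
regular conditionally on the earlier stages. By \ref{pinch}(a), the condition
of Prop.~\ref{crit} holds with $g_k=g$, a fixed function positive almost
everywhere.
\end{proof}

\begin{remark}\label{paste}
In this proof, and in that of Prop.~\ref{plane}, the soup is split into finite
groups, and each group is rewired at finitely many points into finitely many
loops of the sample. Join two soups through the same sample. Then each loop of
either soup is a concatenation of finitely many arcs of the other, and each arc
is used once. This holds for all intensities $\ge\theta_0$ if $d=3$, and for
all intensities if $d=2$. Taking intensities $\theta$ and $2\theta$ we turn one
soup into two independent copies of itself.
\end{remark}

Two lemmas are needed for small intensities.

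\begin{lemma}\label{zeroone}
If $X_\theta=X_{\theta'}$ with positive probability under some joining, then
$X_\theta\sim X_{\theta'}$.
\end{lemma}

\begin{proof}
Let $P,P'$ be the distributions of the two soups on the standard Borel space
$\Om$ of locally finite families of loops, and $\bar P=P+P'$. The translation
$\tau$ by a unit vector is ergodic for both $P$ and $P'$. By assumption there
is a nonzero measure $\pi$ on $\Om\times\Om$, carried by pairs with equal
traces, whose marginals are at most $P$ and $P'$. Let $\pi_k$ be its image
under $\tau^k\times\tau^k$, and $\check\pi_k$ the transpose of $\pi_k$. Choose
$c_k>0$ with $\sum_{k\in\Z}c_k=\frac12$. The symmetric measure
$\sum_kc_k(\pi_k+\check\pi_k)$ has marginals at most $\frac12\bar P$. Add mass
on the diagonal so that they become $\bar P$.

We get a Markov kernel $V$, reversible w.r.t.\ $\bar P$, which a.s.\ preserves
the trace and stays put with probability at least $\frac12$. On $L_2(\bar P)$
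it is self-adjoint with spectrum in $[0,1]$. So $V^n$ converges strongly to the
projection onto the fixed vectors.

A fixed vector $F$ satisfies $F(\tau^k\om)=F(\tau^k\om')$ for all $k$ and
$\pi$-almost all $(\om,\om')$. The ergodic theorem gives
$\int F\,\D P=\int F\,\D P'$. Thus $h=\D(P-P')/\D\bar P$ is orthogonal to all
fixed vectors, and $V^nh\to0$. This means that $PV^n-P'V^n\to0$ in total
variation. Under this condition the two Markov chains, started from $P$ and
$P'$, can be coupled so as to meet a.s.\ (Goldstein \cite{Go}). Their initial
states then have the same trace.
\end{proof}

The next lemma is close to the subcritical part of \cite[Th.~1.2]{JL}. The
recursion used in its proof follows Gou\'er\'e \cite{Gou}.

\begin{lemma}\label{sub}
Let $d=3$. If $\theta$ is small enough then, with positive probability,
$X_\theta$ contains no path joining the spheres $|x|=10$ and $|x|=20$.
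\end{lemma}

\begin{proof}
The loops of diameter $\ge\de$ that meet a ball of radius $\rho$ have finite
measure $\mu$. Indeed, this measure equals
$\int_0^\infty(2\pi t)^{-3/2}t^{-1}\,\Ex(v(\be_t);\diam\be_t\ge\de)\,\D t$,
where $\be_t$ is a closed bridge of duration $t$ and $v$ is the volume of the
$\rho$-neighborhood. The expectation is $O(t)$ as $t\to\infty$ (split $\be_t$
into pieces of unit duration), and $O(e^{-c/t})$ as $t\to0$.

Enclose each loop in the open ball centered at its barycenter, with radius
twice its diameter. Let $p(\de)$ be the probability that the two spheres are
joined by a path within the union of the balls of loops with diameter in
$[\de,1]$. This event depends only on loops with barycenter in $\{|x|\le22\}$,
and $p(\de)=0$ for $\de>1$.

Fix finite $0.1$-nets on the spheres $|x|=12$ and $|x|=18$. Outside an event of
probability $O(\theta)$, no ball of a loop with diameter in $(0.01,1]$ meets
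$\{|x|\le20\}$. In that case a joining path crosses the shell with radii $0.1$
and $0.2$ around some point of each net, within balls of loops with diameter in
$[\de,0.01]$. For two given points these crossings are independent, and by
scaling each has probability $p(100\de)$. Thus, for an absolute constant
$c\ge1$,
\[
p(\de)\le c\,\theta+c\,p(100\de)^2\,.
\]
If $\theta\le1/(4c^2)$, induction gives $p(\de)\le2c\theta\le\frac12$ for all
$\de$.

A path covered by open balls is covered by finitely many of them. So, with
probability at least $\frac12$, the trace of the loops of diameter $\le1$
contains no joining path. Independently, with positive probability no larger
loop meets $\{|x|\le20\}$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{main}}]
For $d=2$ the claim is Prop.~\ref{plane}.

Let $d=3$, $\Theta=\{\theta>0:X_\theta\sim S\}$ and $\theta_*=\inf\Theta$. By
Theorem \ref{small}, $\Theta\supset[\theta_0,\infty)$. The set $S$ a.s.\
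contains a loop that meets both spheres of Lemma \ref{sub}, so $\theta_*>0$.
The set $X_{\theta+\eta}$ is the union of independent copies of $X_\theta$ and
$X_\eta$. By Corollary \ref{absorb}, $\theta\in\Theta$ therefore implies
$\theta+\eta\in\Theta$ for all $\eta>0$. This proves (a).

Suppose that $\theta'=\theta+\eta$ with $\eta>0$, and that
$X_\theta=X_{\theta'}$ with positive probability under some joining. Then
$X_\theta\sim X_{\theta+\eta}$ by Lemma \ref{zeroone}. Adding independent
copies of $X_\eta$ to both sides we get $X_\theta\sim X_{\theta+n\eta}$ for all
$n$. For large $n$ the latter set is distributed like $S$. Hence
$\theta\ge\theta_*$, which proves (b).

Let $d\ge4$. Independent Brownian paths with distinct starting points do not
meet \cite[Ch.~9]{MP}, so the loops of the soup are a.s.\ pairwise disjoint. By
Sierpi\'nski's theorem, a continuum cannot be split into countably many (at
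least two) disjoint nonempty closed sets. Hence the ranges of the loops are
exactly the maximal continua contained in $X_\theta$. The number of those with
diameter in $[1,2]$ inside $[-n,n]^d$, divided by $n^d$, converges a.s.\ to
$c\,\theta$, where $0<c<\infty$ depends only on $d$. So traces of different
intensities are a.s.\ different.
\end{proof}

\end{document}
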